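\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Main Theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\DeclareMathOperator{\Lk}{Lk}

\title{Artin groups of rank three are biautomatic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Artin group on three generators is biautomatic. This includes the hyperbolic types $(2,m,n)$ with $m$ and $n$ odd, which have no geometric action on a two-dimensional CAT(0) complex. The dual Garside structure of Delucchi, Paolini, and Salvetti provides a non-proper action on such a complex, whose vertex stabilizers are generated by Coxeter elements, and we show that directed geodesics of this complex lift to a biautomatic structure. The method also applies to a family of Artin groups of arbitrary rank.
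\end{abstract}

\maketitle

\section{Introduction}

A long-standing problem asks whether all Artin groups are biautomatic (see \cite{ChaProblems}). Thurston answered it for braid groups \cite{ECH}, and Charney for all spherical Artin groups \cite{Cha92}. Further cases followed: extra-large type \cite{Pei96}, large type on three generators \cite{BM00}, almost large type \cite{HO20}, FC type \cite{HO21}, and cyclic type \cite{HH}. The corresponding problem for Coxeter groups was recently solved by Osajda and Przytycki \cite{OP25}.

For Artin groups, the problem has remained open already in rank three. Brady and McCammond \cite{BM00} treated the case where all three labels are at least $3$, but none of the classes above contains the hyperbolic types $(2,m,n)$ with $m$ and $n$ finite. The first example is
\[
\< a,b,c \mid ac=ca,\ aba=bab,\ bcbcbcb=cbcbcbc \>.
\]
There is an obstruction to extending the method of \cite{BM00}. Brady and Crisp \cite{BC02} showed that, when $m$ and $n$ are odd, these groups do not act geometrically on any two-dimensional CAT(0) complex. In this paper, we complete the rank-three case by allowing actions that are not proper.

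\subsection{Collapsing the Coxeter element}

Let $W$ be a Coxeter group of rank $3$, with Coxeter element $w$ and Artin group $G_W$. Delucchi, Paolini, and Salvetti \cite{DPS} proved that the noncrossing partition poset $[1,w]$ is a lattice and defines a Garside structure on $G_W$. When $W$ is infinite, this structure has infinitely many simple elements, so its normal form is not a language over a finite alphabet.

We use the lattice property as a curvature condition. Take the Cayley complex of the Brady--McCammond presentation and collapse each coset of $\<w\>$ to a single vertex. Every link of the resulting complex embeds in the Hasse diagram of the proper part of $[1,w]$, and so has girth at least $6$. The geometry of the Coxeter axis shows that edge stabilizers are trivial.

A geodesic of this complex lifts to a path in $G_W$ once a power of $w$ is inserted at each turn. For neighboring lifts to fellow travel \emph{synchronously}, the differences between their exponents must not accumulate. We show that two neighboring directed geodesics can make large turns only at vertices they share, and that their exponents then agree with at most one exception.

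\subsection{Contributions}

\begin{mainthm}[Rank three]\label{main1}
Every Artin group of rank $3$ is biautomatic.
\end{mainthm}

The \emph{presentation graph} of an Artin group has the standard generators as vertices, and an edge for every finite label (including the label $2$).

\begin{mainthm}[Higher rank]\label{main2}
Suppose that the presentation graph of an Artin group has no cycle of length $4$, and that each of its triangles is hyperbolic or of type $(3,3,3)$. Then the Artin group is biautomatic.
\end{mainthm}

Several consequences of biautomaticity were known for the types $(2,m,n)$. These groups have a quadratic Dehn function and a solvable conjugacy problem \cite{HO19}, and their word problem is solvable in quadratic time \cite{BCHMR}. When $m$ or $n$ is even, Hanham \cite{Han02} constructed two-dimensional CAT(0) structures. Whenever such a structure consists of equilateral triangles, biautomaticity follows from \cite{GS,JS06}, and this is how we treat the affine type $(2,3,6)$. When $m$ and $n$ are both odd, to our knowledge not even an automatic structure was known.

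Our proof builds on the following earlier ideas. The quotient of a Garside group by the powers of its Garside element was introduced by Bestvina \cite{Bes99} (see also \cite{CMW04}), and T.~Brady \cite{Bra00} derived nonpositive curvature from the dual structure in the spherical case of rank three. Directed geodesics are due to Januszkiewicz and \'Swi\k{a}tkowski \cite{JS06}, after work of Gersten and Short \cite{GS}. Lifting geodesics from a coned-off space is a familiar technique for relatively hyperbolic groups \cite{Far98,Reb01}. Those results do not apply here, because $G_W$ contains $\Z^2$ and so is not hyperbolic relative to $\<w\>$.

\subsection{Structure}

Section \ref{sec:prelim} collects the results that we quote. In Section \ref{sec:complex}, we construct the collapsed complex. In Section \ref{sec:geodesics}, we describe how a directed geodesic changes when one of its endpoints is moved. This leads to a criterion for biautomaticity in Section \ref{sec:criterion}. The two main theorems are deduced in Section \ref{sec:consequences}.

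\section{Preliminaries}\label{sec:prelim}

\subsection{Biautomatic groups}\label{sec:biautomatic}

Let $\A$ be a finite alphabet mapping to a generating set of a group $G$. Write $\overline U\in G$ for the value of a word $U$. Let $\LL$ be a regular language over $\A$ that maps bijectively onto $G$. For $g,h\in G$, denote by $c(g,h)$ the path that starts at $g$, reads the word of $\LL$ representing $g^{-1}h$ at unit speed, and then stays at $h$.

We say that two paths \emph{fellow travel} if their distance at equal times and the difference of their lengths are bounded. Here and below, all bounds are independent of the paths. The language $\LL$ is a \emph{biautomatic structure} if $c(g,h)$ fellow travels with $c(gs,h)$ and with $c(g,hs)$, for all $g,h\in G$ and all $s$ in some (equivalently, any) finite generating set. A group is biautomatic if and only if it has such a language \cite[Sections 2.3 and 2.5]{ECH}.

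Fellow traveling is preserved when a bounded number of paths are concatenated. Biautomaticity is inherited by free products and finite-index subgroups \cite{ECH}, and by quotients by central subgroups \cite{Mos97}.

\subsection{Triangle complexes}

By a \emph{triangle complex} we mean a simply connected, purely two-dimensional simplicial complex in which the link $\Lk(v)$ of every vertex has girth at least $6$. Such a complex is systolic in the sense of \cite{JS06}, and it is CAT(0) when its triangles are equilateral. We do not assume local finiteness. A group that acts properly and cocompactly on a triangle complex is biautomatic \cite[Theorem 13.1]{JS06}.

Let $d$ be the distance in the $1$-skeleton, and fix a vertex $y$. Suppose that all vertices of a simplex $\sigma$ are at distance $n\geq 1$ from $y$. Let $\pi_y(\sigma)$ be the set of vertices at distance $n-1$ from $y$ that are adjacent to all vertices of $\sigma$. The projection lemma \cite[Section 7]{JS06} states that $\pi_y(\sigma)$ is nonempty and spans a simplex together with $\sigma$. In dimension two, it has the following consequences.
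\begin{enumerate}[(P1)]
\item The projection of a vertex is a vertex or an edge.
\item The projection of an edge is a single vertex.
\item The three vertices of a triangle are never equidistant from $y$.
\end{enumerate}

\subsection{Standard and dual Artin groups}\label{sec:dual}

Let $(W,S)$ be a Coxeter system with $S=\{a,b,c\}$ and finite labels $m_1,m_2,m_3$. Suppose that it is \emph{hyperbolic}, meaning that $\frac1{m_1}+\frac1{m_2}+\frac1{m_3}<1$. Then $W$ acts on the hyperbolic plane as a triangle group.

Let $w=abc$ and let $l$ be the reflection length. The relation $x\leq y$ means that $l(x)+l(x^{-1}y)=l(y)$. The interval $[1,w]$ is a graded poset of rank $3$, and $\varphi(x)=w^{-1}xw$ is an automorphism of it. The dual Artin group is generated by the elements of $[1,w]$, with a relation $x\cdot(x^{-1}y)=y$ whenever $x\leq y\leq w$.

\begin{theorem}[{\cite[Corollary 3.3, Theorems 4.2 and 7.1]{DPS}}]\label{thm:dps}
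In this setting, the following hold.
\begin{enumerate}[(i)]
\item The isometry $w$ is a glide reflection, and its axis is not a reflection line of $W$.
\item The poset $[1,w]$ is a lattice.
\item The natural map from $G_W$ to the dual Artin group is an isomorphism.
\end{enumerate}
\end{theorem}

We use (iii) to regard $[1,w]$ as a subset of $G_W$. The homomorphism $\lambda\colon G_W\to\Z$ that sends each standard generator to $1$ restricts to $l$ on this subset. For $x\in[1,w]$, the identity $w^{-1}xw=\varphi(x)$ also holds in $G_W$, because $w=x\cdot(x^{-1}w)=(x^{-1}w)\cdot\varphi(x)$.

A dihedral Artin group with generators $s,t$ has a dual presentation. Its generators are $u=st$ and the reflections of the dihedral Coxeter group, and it has a relation $rr'=u$ for each factorization of $u$ into two reflections. The union of these presentations for $u=ab,ac,bc$ is a presentation of $G_W$ \cite{BM00}. We denote its Cayley complex by $Z$. Thus $Z$ is simply connected, has vertex set $G_W$, and has a triangle with vertices $g,gr,gu$ for every $g\in G_W$ and every relation $rr'=u$.

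\section{The collapsed complex}\label{sec:complex}

Throughout this section, we keep the assumptions of Section \ref{sec:dual}.

\begin{definition}
Let $X_w$ be the simplicial complex with vertex set $G_W/\<w\>$ whose simplices are the images of the cells of $Z$. We denote the vertex $\<w\>$ by $o$.
\end{definition}

The \emph{type} of a vertex $go$ is $\lambda(g) \bmod 3$. It is well defined because $\lambda(w)=3$. The three vertices of a triangle of $Z$ map to vertices of distinct types, so $X_w$ is purely two-dimensional. The group $G_W$ acts on $X_w$ with finitely many orbits of simplices. It is transitive on vertices, and the stabilizer of $o$ is $\<w\>\cong\Z$.

\begin{lemma}\label{lem:link}
The link $\Lk(o)$ is isomorphic to a subgraph of the Hasse diagram of $[1,w]\setminus\{1,w\}$, with $x$ corresponding to the vertex $xo$. In particular, it has girth at least $6$.
\end{lemma}

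\begin{proof}
For a factorization $w=r_1r_2r_3$ into reflections, set $\tau(r_1,r_2,r_3)=\{o,r_1o,r_1r_2o\}$. Every triangle of $X_w$ is a translate of such a set. We have
\begin{align*}
w^{-1}\tau(r_1,r_2,r_3)&=\tau(\varphi(r_1),\varphi(r_2),\varphi(r_3)),\\
r_1^{-1}\tau(r_1,r_2,r_3)&=\tau(r_2,r_3,\varphi(r_1)),
\end{align*}
where the second identity uses $r_1^{-1}o=r_1^{-1}wo=r_2r_3o$. If $g\,\tau(r_1,r_2,r_3)$ contains $o$, then $g$ belongs to $\<w\>$, $\<w\>r_1^{-1}$, or $\<w\>r_2^{-1}r_1^{-1}$. Hence every triangle containing $o$ has the form $\{o,xo,yo\}$ with $1<x<y<w$.

If $xo=x'o$ with $x,x'\in[1,w]\setminus\{1,w\}$, then $x'=xw^k$ for some $k$, and applying $\lambda$ gives $k=0$. This proves the first claim. The Hasse diagram is bipartite. A cycle of length $4$ in it would give two reflections with two distinct minimal upper bounds, contradicting Theorem \ref{thm:dps}(ii).
\end{proof}

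\begin{lemma}
The complex $X_w$ is simply connected.
\end{lemma}

\begin{proof}
It is connected because it is an image of $Z$. Given a closed edge path in $X_w$, lift each of its edges to an edge of $Z$. The end of each lift and the start of the next lie in the same coset of $\<w\>$.

Now $g$ is joined to $gw$ in $Z$ by the two-edge path $g,\ g\cdot ab,\ g\cdot ab\cdot c$. Its image in $X_w$ is an edge followed by its reverse. We can therefore join the lifts into a loop in $Z$ whose image is homotopic to the original loop. This loop is null-homotopic in $Z$.
\end{proof}

\begin{lemma}
The group $\<w\>$ acts freely on the set of simplices of $\Lk(o)$.
\end{lemma}

\begin{proof}
Since $w$ preserves types, it is enough to consider vertices. Suppose that $w^k$ fixes $xo$, where $1<x<w$. Then $\varphi^{-k}(x)=x$, so $w^k$ commutes in $W$ with both $x$ and $x^{-1}w$. One of these two elements is a reflection, and $w^k$ preserves its fixed line. If $k\neq0$, the only line preserved by $w^k$ is the axis of $w$, which is not a reflection line. Hence $k=0$.
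\end{proof}

The three lemmas give the following result.

\begin{theorem}\label{thm:complex}
The complex $X_w$ is a triangle complex on which $G_W$ acts vertex-transitively. The stabilizer $\<w\>$ of $o$ acts freely on the simplices of $\Lk(o)$, with finitely many orbits.
\end{theorem}

\section{Directed geodesics}\label{sec:geodesics}

In this section, $X$ is an arbitrary triangle complex. The constructions are those of \cite{JS06}, specialized to dimension two. We include proofs because we need the exact shape of neighboring geodesics, and not only a bound on their distance.

\subsection{Steps and turns}

A \emph{rhombus} is a union of two distinct triangles with a common edge. That edge is its \emph{diagonal}, and the other two vertices are its \emph{tips}. A \emph{step} from $u$ to $v$ is an edge with endpoints $u,v$ or a rhombus with tips $u,v$. The \emph{direction} of a step at one of its endpoints is a simplex in the link of that endpoint: the other endpoint for an edge, and the diagonal for a rhombus.

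A \emph{chain} is a sequence of steps, each starting where the previous one ends. The endpoints of the steps are its \emph{nodes}. The \emph{turn} at an intermediate node $v$ is the pair $(\alpha,\beta)$ of directions at $v$ of the incoming and outgoing steps. For any two simplices $\alpha,\beta$ of $\Lk(v)$, let $\angle(\alpha,\beta)$ be the least distance in $\Lk(v)$ between a vertex of $\alpha$ and a vertex of $\beta$. We call the pair $(\alpha,\beta)$ \emph{tight} if $\angle(\alpha,\beta)\leq3$.

\begin{definition}
The \emph{directed geodesic} $\gamma(x,y)$ is the chain from $x$ to $y$ that leaves each node $v\neq y$ as follows. If $\pi_y(v)$ is a vertex, it takes the edge to that vertex. If $\pi_y(v)$ is an edge, it takes the rhombus with diagonal $\pi_y(v)$ and tips $v$ and $\pi_y(\pi_y(v))$.
\end{definition}

\begin{lemma}\label{lem:local}
A chain is a directed geodesic if and only if each of its turns $(\alpha,\beta)$ satisfies
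\begin{equation}\label{eq:turn}
\angle(\alpha,\beta)\geq 3 \ \text{ if $\alpha$ is a vertex},\qquad
\angle(\alpha,\beta)\geq 2 \ \text{ if $\alpha$ is an edge}.
\end{equation}
\end{lemma}

\begin{proof}
Let $y$ be the last node. Consider a step from $u$ to $v$, with direction $\alpha$ at $v$, and set $n=d(v,y)$. If $v$ is an intermediate node, let $(\alpha,\beta)$ be the turn at $v$.

Suppose that the chain is a directed geodesic and that $v\neq y$. The vertices of $\alpha$ and $\beta$ are at distances $n+1$ and $n-1$ from $y$, so $\angle(\alpha,\beta)\geq2$. If $\alpha=\{u\}$ and equality holds, then the middle vertex of a shortest path from $\alpha$ to $\beta$ is a second vertex of $\pi_y(u)$. This is impossible, because $\pi_y(u)=\{v\}$.

Conversely, assume \eqref{eq:turn}. By induction, we may suppose that the part of the chain after $v$ is $\gamma(v,y)$. If $n\geq1$, a neighbor of $v$ at distance $n-1$ from $y$ belongs to $\beta$. By (P2), a neighbor at distance $n$ is adjacent in $\Lk(v)$ to a vertex of $\beta$. Therefore the vertices of $\alpha$ are at distance $n+1$ from $y$. This also holds if $n=0$.

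\emph{Case 1:} $\alpha=\{u\}$. A second vertex of $\pi_y(u)$ would be a neighbor of $v$ at distance $n$ from $y$, adjacent to $u$ in $\Lk(v)$. This would force $n\geq1$ and $\angle(\alpha,\beta)\leq2$. Hence $\pi_y(u)=\{v\}$.

\emph{Case 2:} $\alpha$ is an edge. Then $\pi_y(\alpha)=\{v\}$ by (P2), so $d(u,y)\neq n$. Also $d(u,y)\neq n+1$ by (P3). Hence $d(u,y)=n+2$ and $\pi_y(u)=\alpha$.

In both cases, the step from $u$ to $v$ is the first step of $\gamma(u,y)$.
\end{proof}

\subsection{Moving an endpoint}

Moving the initial vertex produces two interlaced sequences of rhombi.

\begin{lemma}[Zigzags]\label{lem:zigzag}
Let $x'\in\pi_y(x)$. For some $n\geq0$, there are vertices $z_0=x,\ z_1=x',\ z_2,\dotsc,z_{n+1}$ and steps $R_1,\dotsc,R_{n+1}$ with the following properties.
\begin{enumerate}[(i)]
\item For $i\leq n$, the step $R_i$ is a rhombus from $z_{i-1}$ to $z_{i+1}$ whose diagonal contains $z_i$. The step $R_{n+1}$ is the edge from $z_n$ to $z_{n+1}$.
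\item The chain $\gamma(x,y)$ consists of the $R_i$ with $i$ odd, followed by $\gamma(z_{n+1},y)$. The chain $\gamma(x',y)$ consists of the $R_i$ with $i$ even, followed by $\gamma(z_{n+1},y)$.
\item For $1\leq i\leq n$, we have $\angle(z_{i-1},z_{i+1})\leq2$ in $\Lk(z_i)$. In particular, all turns of the two chains before $z_{n+1}$ are tight.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $z_i$ and $z_{i+1}\in\pi_y(z_i)$ have been defined. Let $R_{i+1}$ be the first step of $\gamma(z_i,y)$. If it is an edge, stop and set $n=i$. Otherwise, its diagonal contains $z_{i+1}$, and its other tip $z_{i+2}$ belongs to $\pi_y(z_{i+1})$. The process ends because the distance from $y$ decreases. This gives (i) and (ii). The two triangles of $R_i$ provide the path required in (iii).
\end{proof}

Moving the final vertex produces a strip of triangles.

\begin{lemma}[Strips]\label{lem:strip}
Let $y,y'$ be adjacent vertices with $d(x,y')=d(x,y)+1$. Then one of the following holds.
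\begin{enumerate}[(i)]
\item The chain $\gamma(x,y')$ consists of $\gamma(x,y)$ followed by the edge $yy'$.
\item The two chains agree up to a node $v_0$. After it, $\gamma(x,y)$ follows an edge path $v_0,v_1,\dotsc,v_n=y$ with $n\geq1$. The chain $\gamma(x,y')$ takes a rhombus with diagonal $v_1v_1'$ to a vertex $v_2'$, and then follows an edge path $v_2',\dotsc,v_{n+1}'=y'$. The sets
\[
\{v_{i-1},v_i,v_i'\},\qquad \{v_i,v_i',v_{i+1}'\}\qquad(1\leq i\leq n)
\]
are triangles, and all turns of the two chains after $v_0$ are tight.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ be the set of vertices $v$ with $d(v,y')=d(v,y)+1$. It contains $x$. For $v\in I\setminus\{y\}$, the triangle inequality gives $\pi_y(v)\subseteq I\cap\pi_{y'}(v)$. If $\pi_y(v)=\pi_{y'}(v)$, this inclusion and (P2) show that $\gamma(v,y)$ and $\gamma(v,y')$ have the same first step. If this happens at every node of $\gamma(x,y)$ other than $y$, then (i) holds.

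Otherwise, let $v_0$ be the first node where the projections differ. By (P1), the following holds for $i=1$:
\begin{equation}\label{eq:strip}
\pi_y(v_{i-1})=\{v_i\},\qquad \pi_{y'}(v_{i-1})=\{v_i,v_i'\},\qquad v_i'\neq v_i.
\end{equation}
Given \eqref{eq:strip}, let $v_{i+1}'$ be the projection of the edge $v_iv_i'$ towards $y'$. If $v_i=y$, then $v_{i+1}'=y'$ and we stop with $n=i$. If not, then $v_{i+1}'\notin\pi_y(v_i)$, since otherwise $d(v_i',y)\leq d(v_i,y)$ and $v_i'\in\pi_y(v_{i-1})$. So the two projections of $v_i$ differ, and \eqref{eq:strip} holds for $i+1$. This yields the triangles and the description of $\gamma(x,y)$.

For $2\leq i\leq n$, the vertices $v_{i-1}',v_{i-1},v_i,v_{i+1}'$ form a path in $\Lk(v_i')$. They are distinct, by \eqref{eq:strip} and by their distances from $y'$. Since the link has girth at least $6$, this path is a geodesic of the link. Hence the turns of the proposed chain from $v_0$ to $y'$ are tight and satisfy \eqref{eq:turn}. By Lemma \ref{lem:local}, this chain is $\gamma(v_0,y')$. Finally, for $1\leq i<n$, the path $v_{i-1},v_i',v_{i+1}',v_{i+1}$ in $\Lk(v_i)$ shows that the turn at $v_i$ is tight.
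\end{proof}

\section{A criterion for biautomaticity}\label{sec:criterion}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:criterion}
Let $G$ act vertex-transitively on a triangle complex $X$, and let $V$ be the stabilizer of a vertex $o$. Suppose that $V$ acts freely on the simplices of $\Lk(o)$, with finitely many orbits. If $V$ is biautomatic, then so is $G$.
\end{theorem}

\subsection{Construction of the language}

The hypotheses imply that links are locally finite, so every edge lies in finitely many triangles. In particular, the set $\Sigma$ of $G$-orbits of (oriented) steps is finite.

A \emph{flag} is a pair $(v,\alpha)$, where $\alpha$ is a simplex of $\Lk(v)$. The group $G$ acts freely on flags, with finitely many orbits. We can therefore choose a $G$-equivariant map $p$ from flags to $G$ such that $p(v,\alpha)\,o=v$. For a triangle $\theta$ and a vertex $v\in\theta$, write $p_v(\theta)=p(v,\theta\setminus\{v\})$. Each of the next two statements concerns finitely many $G$-orbits of configurations, and so follows from equivariance.
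\begin{enumerate}[(F1)]
\item If two flags are contained in a common triangle or rhombus, then their images under $p$ differ on the right by an element of a fixed finite set.
\item There is a finite set $F\subseteq V$ that contains $p(v,\alpha)^{-1}p(v,\beta)$ for every tight pair $(\alpha,\beta)$ in $\Lk(v)$.
\end{enumerate}

Fix a biautomatic structure $\LL_V$ for $V$ over an alphabet $\A_V$. After adding finitely many letters and changing finitely many words, we may assume that \textbf{every element of $F$ is represented in $\LL_V$ by a single letter}.

Consider a step from $u$ to $v$, with directions $\beta$ at $u$ and $\alpha$ at $v$. Its \emph{departure point} is $q=p(u,\beta)$ and its \emph{arrival point} is $q'=p(v,\alpha)$. The following depend only on the orbit $s\in\Sigma$ of the step:
\[
\overline s=q^{-1}q'\in G,\qquad \beta_s=q^{-1}\beta\subseteq\Lk(o),\qquad \alpha_s=(q')^{-1}\alpha\subseteq\Lk(o).
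\]
We use $\A=\A_V\sqcup\Sigma$ as our alphabet.

\begin{definition}
Let $g,h\in G$. Suppose that the steps of $\gamma(go,ho)$ have orbits $s_1,\dotsc,s_k$, departure points $q_1,\dotsc,q_k$, and arrival points $q_1',\dotsc,q_k'$. Set $q_0'=g$ and $q_{k+1}=h$. Let $T_i\in\LL_V$ be the word representing $(q_i')^{-1}q_{i+1}\in V$, which we call the \emph{vertex word} at the $i$-th node. Define
\[
U(g,h)=T_0\,s_1\,T_1\dotsm s_k\,T_k.
\]
\end{definition}

The word $U(g,h)$ represents $g^{-1}h$ and depends only on this element. So the language $\LL=\{U(1,h)\mid h\in G\}$ maps bijectively onto $G$. By (F2), the vertex word at a tight turn is a single letter.

\begin{lemma}\label{lem:regular}
The language $\LL$ is regular.
\end{lemma}

\begin{proof}
Take any word $T_0s_1T_1\dotsm s_kT_k$ with $T_i\in\LL_V$ and $s_i\in\Sigma$. For each $i$, there is a unique step in the orbit $s_i$ whose departure point is the value of the prefix preceding $s_i$. These steps form a chain starting at $o$. The word belongs to $\LL$ if and only if this chain is a directed geodesic.

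The $i$-th turn of the chain is a translate of $(\alpha_{s_i},\overline{T_i}\,\beta_{s_{i+1}})$. Since $\Lk(o)$ is locally finite and $V$ acts freely on it, condition \eqref{eq:turn} excludes only finitely many words $T_i$ for each pair $(s_i,s_{i+1})$. By Lemma \ref{lem:local}, $\LL$ is obtained from the regular language $\LL_V(\Sigma\LL_V)^*$ by forbidding finitely many subwords.
\end{proof}

\subsection{Fellow traveling}

Let $c(g,h)$ be the path that reads $U(g,h)$ from $g$. Multiplying $g$ or $h$ on the right by a generator of $V$ changes only the first or the last vertex word. The two paths then fellow travel, because $\LL_V$ is a biautomatic structure.

Since $X$ is connected and every edge lies in a triangle, $G$ is generated by $V$ and the finitely many elements $p_v(\theta)^{-1}p_{v'}(\theta)$. It remains to move one endpoint of a path from $p_v(\theta)$ to $p_{v'}(\theta)$, where $v\neq v'$ are vertices of a triangle $\theta$.

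We may assume that $v$ and $v'$ are at different distances from the vertex $z$ at the other end of the directed geodesic. Indeed, if they are equidistant, let $\theta^*=\{v,v',v''\}$ with $v''=\pi_z(vv')$. By (F2), replacing $\theta$ with $\theta^*$ multiplies the two endpoints by elements of $F$. We can then move from $p_v(\theta^*)$ to $p_{v'}(\theta^*)$ by way of $p_{v''}(\theta^*)$. The next two lemmas cover the remaining moves.

\begin{lemma}\label{lem:left}
Let $x,x'$ be vertices of a triangle $\theta$ with $x'\in\pi_{ho}(x)$. Then $c(p_x(\theta),h)$ and $c(p_{x'}(\theta),h)$ fellow travel.
\end{lemma}

\begin{proof}
We use the notation of Lemma \ref{lem:zigzag}, with $y=ho$. At $x=z_0$, both $\theta\setminus\{x\}$ and the outgoing direction contain $z_1$. If $n\geq1$, then at $x'=z_1$ the simplex $\theta\setminus\{x'\}$ contains $z_0$ and the outgoing direction contains $z_2$. These two pairs are tight, as are all turns before $z_{n+1}$.

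Consequently, each path spends exactly two letters on each of its steps $R_i$. The numbers of such steps in the two paths differ by at most one. Since $R_i$ and $R_{i+1}$ share the edge $z_iz_{i+1}$, (F1) shows that these initial portions fellow travel.

The two vertex words at $z_{n+1}$ end at the same element of $G$. They start at elements of the form $p(z_{n+1},\alpha)$ with $z_n\in\alpha$, and these differ by an element of $F$. Hence these portions also fellow travel. After them, the paths coincide.
\end{proof}

\begin{lemma}\label{lem:right}
Let $y,y'$ be vertices of a triangle $\theta$ with $d(go,y')=d(go,y)+1$. Then $c(g,p_y(\theta))$ and $c(g,p_{y'}(\theta))$ fellow travel.
\end{lemma}

\begin{proof}
We consider the two cases of Lemma \ref{lem:strip}, with $x=go$.

\emph{Case (i).} The paths coincide until their vertex words at $y$ begin. These words end at $p_y(\theta)$ and $p(y,\{y'\})$, which differ by an element of $F$, so they fellow travel. The first path then stops, and the second reads two more letters.

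\emph{Case (ii).} The paths coincide until their vertex words at $v_0$ begin. These words end at $p(v_0,\{v_1\})$ and $p(v_0,\{v_1,v_1'\})$, which differ by an element of $F$, so they fellow travel. Each path then takes $n$ steps, with tight turns between them.

The final vertex words are also single letters. At $y=v_n$, the incoming direction $v_{n-1}$ is joined to $y'\in\theta$ by the path $v_{n-1},v_n',y'$ in $\Lk(y)$. At $y'$, the incoming direction contains $v_n'$, which is adjacent to $y\in\theta$ in $\Lk(y')$.

Thus each path has exactly $2n$ letters left after its vertex word at $v_0$. The $i$-th remaining steps of both paths lie in the rhombus $\{v_{i-1},v_i,v_i'\}\cup\{v_i,v_i',v_{i+1}'\}$. By (F1), these final portions fellow travel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
The language $\LL$ maps bijectively onto $G$ and is regular by Lemma \ref{lem:regular}. The reductions above and Lemmas \ref{lem:left} and \ref{lem:right} show that it is a biautomatic structure.
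\end{proof}

\section{Consequences for Artin groups}\label{sec:consequences}

\subsection{Rank three}

In the affine case, a nontrivial power of $w$ commutes with some reflections of $[1,w]$, so Theorem \ref{thm:complex} does not extend to it. For the type $(2,3,6)$, we use instead a presentation due to Hanham \cite{Han02} (see also \cite{WY}). We check that it carries an equilateral structure.

\begin{proposition}\label{prop:g2}
The Artin group of type $(2,3,6)$ acts freely and cocompactly on a triangle complex.
\end{proposition}

\begin{proof}
Consider the group
\[
\< a,d,e,f,x,y \mid d=xa,\ d=ex,\ y=ea,\ ye=ay,\ fe=af,\ f=dxd \>.
\]
Eliminating $d$, $y$, and $f$ leaves the relations $eae=aea$, $xa=ex$, and $ex^3ae=aex^3a$. Set $b=aea^{-1}=e^{-1}ae$ and $c=b^{-1}x$. The three relations become $aba=bab$, $ac=ca$, and $(bc)^3=(cb)^3$. So this is the Artin group of type $(2,3,6)$.

In the presentation complex, give $f$ length $2$ and the other edges length $1$. Realize the six cells as three equilateral triangles, two parallelograms, and a trapezoid, with the corners listed below. Here $g^+$ and $g^-$ denote the initial and terminal ends of the edge $g$.
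\[
\begin{array}{l|l|l}
\text{cell} & \text{angle }\pi/3 & \text{angle }2\pi/3\\ \hline
d=xa & d^+x^+,\ x^-a^+,\ a^-d^- & \\
d=ex & d^+e^+,\ e^-x^+,\ x^-d^- & \\
y=ea & y^+e^+,\ e^-a^+,\ a^-y^- & \\
ye=ay & y^+a^+,\ e^-y^- & y^-e^+,\ a^-y^+\\
fe=af & f^-e^+,\ a^-f^+ & f^+a^+,\ e^-f^-\\
f=dxd & f^+d^+,\ f^-d^- & d^-x^+,\ x^-d^+
\end{array}
\]
Measure lengths in the link of the vertex in units of $\pi/3$. The link contains the two hexagons
\[
(d^+,x^+,e^-,y^-,a^-,f^+)\qquad\text{and}\qquad(e^+,y^+,a^+,x^-,d^-,f^-),
\]
whose vertices we index by $0,\dotsc,5\in\Z/6$. The remaining edges go from the first hexagon to the second. A short edge, of length $1$, joins $i$ to $i$ for each even $i$. A long edge, of length $2$, joins $j$ to $j+3$ for each $j$.

Consider an embedded cycle with exactly two of these crossing edges. Its length is at least $1+1+2+2$ if both are short, and at least $2+2+1+1$ if both are long. If there is one of each kind, its length is at least $1+2+3$, because the distances from $i$ to $j$ and to $j+3$ add up to $3$. A cycle with four or more crossing edges contains either two long ones, or one long one and three pairwise disjoint short ones. Its length is again at least $6$.

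Finally, subdivide the cells into unit equilateral triangles. The only new vertex is the midpoint of $f$, whose link consists of three arcs of length $\pi$ with common endpoints. Hence the universal cover is a triangle complex.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main1}]
If some label is infinite, then the group is of FC type and is biautomatic by \cite{HO21}. Assume that all labels are finite. The hyperbolic case follows from Theorems \ref{thm:complex} and \ref{thm:criterion}, with $V=\<w\>\cong\Z$. The spherical case is proved in \cite{Cha92}.

Three affine types remain. The type $(3,3,3)$ is covered by \cite{BM00}. The group of type $(2,4,4)$ is a finite-index subgroup of the four-strand braid group modulo its center \cite{CC05}, so it is biautomatic by the closure properties of Section \ref{sec:biautomatic}. The type $(2,3,6)$ follows from Proposition \ref{prop:g2} and \cite[Theorem 13.1]{JS06}.
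\end{proof}

\subsection{Higher rank}

To glue the complexes $X_w$ together, we encode them by presentations. A \emph{triangular presentation} over a group $V$ consists of a finite set $E$ and finitely many relators $r_1v_1r_2v_2r_3v_3$, with $r_i\in E$ and $v_i\in V$, such that every element of $E$ occurs in a relator. It presents a quotient $G$ of the free product of $V$ and the free group on $E$. Its \emph{link} is the bipartite graph with vertices $(v,r^\pm)$, for $v\in V$ and $r\in E$. There is an edge from $(v,r_i^-)$ to $(vv_i,r_{i+1}^+)$ for every relator, every $i\in\Z/3$, and every $v\in V$.

Such a presentation describes a complex of groups over a one-vertex $2$-complex, with the group $V$ at the vertex and trivial groups elsewhere. If the link has girth at least $6$, then this complex of groups is nonpositively curved, and hence developable \cite[Theorem III.$\mathcal C$.4.17]{BH99}. In that case, $G$ acts on a triangle complex as in Theorem \ref{thm:criterion}. The link of the presentation is $\Lk(o)$, with $(v,r^\pm)$ corresponding to $vr^{\pm1}o$.

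\begin{lemma}\label{lem:pieces}
Let $T$ be an edge, a hyperbolic triangle, or a triangle of type $(3,3,3)$ in a presentation graph. Then the Artin group $G_T$ has a triangular presentation over a trivial or infinite cyclic group $V_T$, such that:
\begin{enumerate}[(i)]
\item its link has girth at least $6$;
\item every $s\in T$ belongs to $E$, and $(1,s^+)$ and $(1,s^-)$ are at distance at least $3$ in the link.
\end{enumerate}
\end{lemma}

\begin{proof}
If $T$ is an edge, take $V_T=1$ and the dual presentation, with $u^{-1}$ in place of $u$ as a generator. Its link is a union of paths of length $3$ with common endpoints. If $T=\{a,b,c\}$ has all labels at least $3$, take the union of these presentations for $u=ab,bc,ca$. Then (i) is the link condition proved in \cite{BM00}. In both cases, no relator contains $ss$, so (ii) holds because the link is bipartite.

Otherwise, $T=\{a,b,c\}$ is hyperbolic, and we may assume that $a$ and $b$ commute. Let $w=abc$ and $V_T=\<w\>$. The group $G_T$ is torsion-free \cite{CD95}, so by Theorem \ref{thm:complex} it acts freely on the edges and triangles of $X_w$. Orient each edge so that the type increases by $1$ along it. Since $X_w$ is simply connected, the action gives a triangular presentation of $G_T$ with link $\Lk(o)$. For $E$ we may take any set of reflections $r$ such that the edges $(o,ro)$ represent the orbits of edges.

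Two such edges are in the same orbit exactly when the reflections are in the same $\varphi$-orbit. Now $w$ is the product of the half-turn $ab$ and the reflection $c$. Its axis passes through the center of the half-turn, where it crosses the lines of $a$ and $b$. It crosses the line of $c$ at half a translation length from that point. Hence $a$, $b$, and $c$ lie in distinct $\varphi$-orbits, and we can include all three in $E$.

Finally, suppose that $so$ were adjacent to $s^{-1}o=s^{-1}wo$ in $\Lk(o)$. Then $s\leq s^{-1}w$ by Lemma \ref{lem:link}, so $w=ssr$ in $W$ for some reflection $r$. This contradicts $l(w)=3$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main2}]
Isolated vertices contribute cyclic free factors, so we may assume that there are none. The maximal cliques of the presentation graph are then edges and triangles. Since there is no cycle of length $4$, every edge lies in a unique maximal clique. It follows that the bipartite incidence graph between generators and maximal cliques has no cycle of length $4$ or $6$. A cycle of length $8$ in it would give a cycle of length $4$ in the presentation graph. So the incidence graph has girth at least $10$.

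Take the union of the presentations of Lemma \ref{lem:pieces} over all maximal cliques, identifying the copies of each standard generator. This is a triangular presentation of the Artin group over the free product $V$ of the groups $V_T$. The group $V$ is free of finite rank, and so is biautomatic. By Theorem \ref{thm:criterion}, it is enough to show that the link has no cycle of length $2$ or $4$.

Suppose that there is such a cycle. By Lemma \ref{lem:pieces}(i), its edges do not all come from one clique. Split it into maximal segments $\sigma_1,\dotsc,\sigma_k$ coming from cliques $T_1,\dotsc,T_k$, where $2\leq k\leq4$ and cyclically consecutive cliques are distinct. The segment $\sigma_i$ ends at a vertex $(v_i,s_i^\pm)$ with $s_i\in T_i\cap T_{i+1}$. With indices modulo $k$, the elements $h_i=v_{i-1}^{-1}v_i\in V_{T_i}$ satisfy $h_1\dotsm h_k=1$. In particular, $h_i=1$ if $T_i$ occurs only once in the list.

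Call $\sigma_i$ \emph{returning} if $s_{i-1}=s_i$. By Lemma \ref{lem:pieces}, a returning segment with $h_i=1$ has length at least $3$.

The closed walk $T_1,s_1,\dotsc,T_k,s_k$ in the incidence graph has length at most $8$, so it traces out a tree. This tree has at least two leaves. All its leaves are cliques, and every visit to a leaf is a returning segment. If two leaves are each visited once, then our cycle has length at least $6$, which is a contradiction.

Otherwise, some leaf is visited twice. Then $k=4$ and all the $s_i$ are equal. All four segments are returning and have length $1$, so every $h_i$ is nontrivial. Thus $h_1h_2h_3h_4$ is a nonempty reduced word in the free product $V$, which is again a contradiction.
\end{proof}

\end{document}
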